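\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage{epigraph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}
\title{How Much Talk?\\ \large Set Disjointness at Every Error Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties each hold a subset of an $n$-element set and exchange bits to learn whether the subsets meet. We determine the number of bits they need, up to $o(n)$, for every error probability $\epsilon\in(0,1/2)$. The leading constant had been known only in the limit $\epsilon\to0$. It is the value of a Wald problem in which the cost of evidence and the chance of error are assessed under different priors, and we solve that problem with one ordinary differential equation. The constant equals the one-sided information cost of AND at error $\epsilon/(1-\epsilon)$, which proves a corrected form of a conjecture of Dagan, Filmus, Hatami and Li. At $\epsilon=1/3$ it is approximately $0.16$.
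\end{abstract}

\noindent\textbf{\textit{JEL Classifications:}} C61, D83
\newpage
\setlength{\epigraphwidth}{3.3in}
\epigraph{It is better that ten guilty persons escape, than that one innocent suffer.}{William Blackstone}

\section{Introduction}

How many bits must two people exchange to discover whether their lists share a name? Alice and Bob each hold a list drawn from $n$ suspects. A suspect is guilty if he is on both lists and innocent otherwise. After talking, the two either convict, by declaring that someone is guilty, or acquit. They may toss coins, and on each pair of lists they may be wrong with probability at most $\epsilon$. This is the \textit{set disjointness} problem. Write $R_\epsilon(n)$ for the fewest bits that suffice in the worst case.

We ask three things. 1. What is the limit of $R_\epsilon(n)/n$ for a fixed $\epsilon$, such as the customary $1/3$? 2. What does the cheapest conversation look like? 3. How do wrongful convictions trade off against wrongful acquittals?

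Disjointness is the standard hard problem of communication complexity, and lower bounds for streaming algorithms, data structures and auctions are derived from it. That $R_\epsilon(n)$ grows linearly is due to \cite{ks} and \cite{razborov}. \cite{bgpw} show that the constant tends to $0.4827\ldots$ as $\epsilon\to0$. \cite{dfhl} show that it falls short of this limit by an amount of order $\epsilon\log(1/\epsilon)$, and they conjecture that it equals a certain one-sided information cost of the two-bit AND function. To our knowledge, neither that cost nor the constant has been determined for any $\epsilon\in(0,1/2)$.

Our approach comes from \cite{jw}. They study an investigator who pays for evidence under one prior and answers to a decision-maker who holds another. They use Bayes' rule to restate the decision-maker's criterion in terms of the investigator's posterior. The sampling problem then becomes a static choice of a distribution over posteriors, and a tangency condition locates the belief at which the case is dropped. Disjointness has the same structure in an extreme form. The cost of a conversation is assessed under a prior that gives guilt probability zero, whereas its error is assessed by someone certain of guilt. Both quantities nevertheless turn out to be expectations of functions of one posterior.

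We solve the resulting problem exactly. The party less likely to have listed the suspect does the talking, and the case is dropped when that party's odds fall to a boundary given by a differential equation. If the guilty may escape with probability $\delta$, the cost at the hardest prior is an explicit function $c(\delta)$. Our main result is
\[R_\epsilon(n)=\frac{n}{\ln 2}\,c\!\left(\frac{\epsilon}{1-\epsilon}\right)+o(n)\qquad\text{for every }\epsilon\in(0,1/2).\]
The conjectured formula has $c(\epsilon)$ in place of $c(\epsilon/(1-\epsilon))$. A coin toss is enough to show that the argument must be changed. The difficulty lies in computing $c$ and in proving that nothing beats the coin toss.

In Section \ref{kind} we let the two kinds of error differ. Only one ratio of probabilities matters, even when acquittals are subexponentially rare.

\subsection{Related Work}

\cite{bjks} prove the linear lower bound by reducing $n$ suspects to one, and \cite{br} show that internal information cost equals amortized communication. We use the sampling protocol of the latter paper. \cite{bm} and \cite{gw} determine, up to constant factors, how the complexity behaves as the error approaches $1/2$ and for general acceptance probabilities. The ratio that appears in Section \ref{kind} already appears in \cite{gw}.

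\cite{mi} and \cite{bgpw} characterize zero-error information costs by separately concave envelopes, in the sense of \cite{ah}, and solve the case of AND. Our optimal conversation is their continuous ``buzzer'' with a stopping boundary added. \cite{dfhl} also pass between two priors, which they call real and pretend, and they prove the upper bound that motivates their conjecture. We include a direct proof of the upper bound to keep the paper self-contained. Smooth fit across a switching curve, which yields our differential equation, is used in \cite{msv}. Our lower bound conditions on the verdict and charges for the violations of Markov conditions that result. That device is taken from the strong converses of \cite{tw}. What we add to it is a concavity estimate that does not deteriorate with the number of rounds.

On the economics side, the static form of the Wald problem is due to \cite{ms}, concavification with costly signals to \cite{gk}, and the map between posteriors under different priors to \cite{ac}. \cite{yy} give a recent general treatment of such reductions.

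\section{The Model}

Alice holds $x\in\{0,1\}^n$ and Bob holds $y\in\{0,1\}^n$. The pair is \textit{disjoint} if no $i$ has $x_i=y_i=1$. A \textit{protocol} of length $L$ is a publicly drawn binary tree of depth at most $L$. At each internal node a designated party sends a bit that depends on his or her input, and each leaf is labeled ``convict'' or ``acquit.'' Private coins are a special case. $R_\epsilon(n)$ is the least length of a protocol that errs with probability at most $\epsilon$ on every input. Logarithms are natural, so information is measured in nats.

We first describe the problem with a single suspect, in which $x$ and $y$ are bits.

\begin{definition}
An \textbf{investigation} is a conversation with finitely many alternating rounds, finite message sets and private coins. It ends in a verdict and never convicts on the inputs $00$, $10$ and $01$. Its \textbf{miss probability} $q$ is the probability that it acquits on the input $11$.
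\end{definition}

A \textit{belief} $\nu$ is a distribution on $\{00,10,01\}$. When $\nu_{00}>0$, its \textit{odds} are $r=\nu_{10}/\nu_{00}$ and $s=\nu_{01}/\nu_{00}$. For $u>0$, let $\mu_u$ be the belief with $r=s=u$, so that $\mu_u(00)=1/(1+2u)$. The \textit{cost} of an investigation with transcript $M$, when $(X,Y)\sim\mu_u$, is
\[I_u=I(M;X\mid Y)+I(M;Y\mid X).\]
Define
\[C_u(\delta)=\inf\{I_u: q\le\delta\}\qquad\text{and}\qquad c(\delta)=\sup_{u>0}C_u(\delta).\]
The cost of a fixed investigation is concave in the prior, so allowing asymmetric priors would not raise the supremum. Thus $c(\delta)/\ln2$ is the quantity that \cite{dfhl} denote by $\mathrm{IC}^0(\mathrm{AND},\delta,1\to0)$.

To make the problem static, put
\[\phi(r)=(1+r)\ln(1+r)-r\ln r,\qquad \phi'(r)=\ln\frac{1+r}{r},\qquad k(r):=-\phi''(r)=\frac1{r(1+r)},\]
and
\[h_1(\nu)=\nu_{00}\phi(r),\qquad h_2(\nu)=\nu_{00}\phi(s),\qquad h=h_1+h_2,\qquad \psi(\nu)=\nu_{00}\,rs.\]
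All four functions of $\nu$ are set to zero when $\nu_{00}=0$. Under $\nu$ we have $H(X\mid Y)=h_1(\nu)$ and $H(Y\mid X)=h_2(\nu)$. If $\nu_M$ is the posterior after the transcript, then
\[\tag{$1$}\label{cost} I_u=h(\mu_u)-\E\,h(\nu_M).\]

The miss probability concerns an input to which $\mu_u$ gives no weight. However, the probability of any transcript factors as $\Prob(M\mid x,y)=f(x)g(y)$. If $f(0)g(0)>0$, the posterior odds are $r=uf(1)/f(0)$ and $s=ug(1)/g(0)$. The likelihood ratio of $11$ against $00$ is therefore $rs/u^2$, and
\[\tag{$2$}\label{translate}\Prob(M)\,\psi(\nu_M)=\psi(\mu_u)\,\Prob(M\mid 11),\qquad\text{where}\quad\psi(\mu_u)=\frac{u^2}{1+2u}.\]
If $f(0)g(0)=0$, the left side of \eqref{translate} is zero. Every transcript that is possible under $00$ acquits, so $\psi(\mu_u)\,q\ge\E\,\psi(\nu_M)$.

Pricing misses with a multiplier $\lambda$, we are led to maximize $\E[h(\nu_M)-\lambda\psi(\nu_M)]$. Not every distribution over posteriors is available, because Alice can move only $r$ and Bob can move only $s$.

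\section{Error and its Price}

\subsection{When There Is One Suspect}

Suppose $r\le s$. We will have Alice talk until her odds either rise to $s$ or fall to a level $\rho(s)$, at which the case is dropped. Tangency at the lower point, together with smoothness where the speakers change, suggests the equation
\[\tag{$3$}\label{ode}\rho'(s)=-\rho(1+\rho)\,\frac{\phi'(\rho)-\phi'(s)}{s-\rho},\qquad\rho(a)=a.\]
Here $a>0$ is a parameter, and the fraction is read as $k(s)$ when $\rho=s$. Write $\rho_a$ for the solution, and set $\ell(s)=\phi'(\rho_a(s))$ and $m(s)=\ell'(s)$.

\begin{lemma}\label{boundary}
For each $a>0$, Equation \ref{ode} has a unique solution on $[a,\infty)$, which is positive and decreases to $0$. Moreover:
\begin{enumerate}
\item[i.] $m$ is nondecreasing, $m(a)=k(a)$, and $m(s)^2\le k(\rho_a(s))\,k(s)$.
\item[ii.] The limit $\lambda(a):=\lim_{s\to\infty}m(s)$ is continuous in $a$ and satisfies $k(a)\le\lambda(a)\le4/a^2$. In particular, it takes every positive value.
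\item[iii.] The ratio $(\lambda(a)-m(s))/k(s)$ is bounded on $[a,\infty)$, and $b(s):=\ell(s)-\lambda(a)s$ is nonincreasing with limit $0$.
\end{enumerate}
\end{lemma}

Fix $a$ and write $\lambda=\lambda(a)$ and $\rho=\rho_a$. Define a symmetric function $V=V_a$ on $[0,\infty)^2$ by setting, for $r\le s$,
\[\tag{$4$}\label{value}V(r,s)=\begin{cases}\phi(r)+\phi(s)-\lambda rs,& s\le a\ \text{ or }\ r\le\rho(s),\\[2pt]
\phi(\rho(s))+\big(r-\rho(s)\big)\,\ell(s)+\phi(s)-\lambda rs,&\text{otherwise.}\end{cases}\]
The first case and its mirror image form the \textit{stopping region}. Let $U(\nu)=\nu_{00}V(r,s)$, with $U=0$ when $\nu_{00}=0$.

\begin{lemma}\label{concave}
$V$ has a locally Lipschitz gradient on $(0,\infty)^2$, and $U\ge h-\lambda\psi$. There is a constant $K>0$, depending only on $a$, such that for every $\eta>0$ the functions
\[U+\eta h_1+\frac{K^2}{\eta}h_2\qquad\text{and}\qquad U+\frac{K^2}{\eta}h_1+\eta h_2\]
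are concave on the whole simplex of beliefs.
\end{lemma}

A message from Alice leaves the expectation of $h_2$ unchanged, so the lemma implies that it cannot raise the expectation of $U$. The lemma also covers messages that leak a little about Bob's bit. Any gain is then paid for by the leak, at a rate that does not depend on how many messages are sent. We will need this when there are many suspects.

\begin{theorem}\label{one}
For $u>0$ and $\delta\in(0,1)$,
\[C_u(\delta)=\sup_{a>0}J(u,a,\delta),\qquad\text{where}\quad J(u,a,\delta):=\frac{2\phi(u)-V_a(u,u)-\lambda(a)\delta u^2}{1+2u}.\]
Consequently,
\[\tag{$\star$}\label{star}c(\delta)=\sup_{0<a\le u}\ \frac1{1+2u}\left[(1-\delta)\lambda(a)u^2-u\ln\frac{u}{\rho_a(u)}+(1+u)\ln\frac{1+u}{1+\rho_a(u)}\right].\]
The function $c$ is positive, convex, continuous and strictly decreasing on $(0,1)$.
\end{theorem}

In a nearly optimal investigation the two odds creep up the diagonal together. Occasionally one of them drops to $\rho_a$ of the other, and the suspect is released. A zero-error conversation would wait for it to drop to $0$. Since $\rho_a>0$, a party who has listed the suspect sometimes lets him go, which helps conceal the bit of a party who has not.

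\subsection{When There Are Many Suspects}

The usual reduction to one suspect averages over all conversations. It therefore treats a protocol that sometimes convicts without talking as a cheap one, although such a protocol is no shorter in the worst case. To avoid this loss we look only at the conversations that acquit. Conditioning on acquittal makes the suspects dependent, and each message may then leak information about the listener's bits. The total leak, however, is at most the logarithm of the reciprocal of the probability of acquittal. Lemma \ref{concave} converts this into the following bound.

\begin{proposition}\label{lower}
For every $u,a>0$ there is a constant $K'$ with the following property. Suppose a protocol of length $L$ acquits every disjoint pair with probability at least $p=e^{-d}$, and acquits every pair with exactly one guilty suspect with probability at most $\delta p$. Then
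\[L\ln2\ \ge\ nJ(u,a,\delta)-K'\left(\sqrt{n(d+1)}+d\right).\]
\end{proposition}

In the other direction, the parties can run a nearly optimal investigation on all suspects at once and compress the messages.

\begin{proposition}\label{upper}
For every $\delta\in(0,1)$ there are protocols of length at most $nc(\delta)/\ln2+o(n)$ that always acquit disjoint pairs and acquit every other pair with probability at most $\delta$.
\end{proposition}

\subsection{How Much Talk?}

The two bounds meet.

\begin{theorem}\label{main}
For every $\epsilon\in(0,1/2)$,
\[\lim_{n\to\infty}\frac{R_\epsilon(n)}{n}=\frac1{\ln2}\,c\!\left(\frac{\epsilon}{1-\epsilon}\right),\]
where $c$ is given by \eqref{star}.
\end{theorem}

Because $c$ is strictly decreasing, the limit is strictly below $c(\epsilon)/\ln2$ at every error level. For $\epsilon=1/3$, numerical integration of Equation \ref{ode} places the supremum in \eqref{star} near $a=0.5$ and $u=0.66$. It gives $R_{1/3}(n)\approx0.16\,n$, compared with $c(1/3)/\ln 2\approx0.23$.\footnote{The decimals in this paper are numerical approximations. No proof relies on them.}

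The formula also sharpens what was known at the two ends of the range. Let
\[c_0(u)=\frac{u+\ln(1+u)-u^2\ln(1+1/u)}{1+2u},\]
and let $u^*$ be its smallest maximizer.

\begin{proposition}\label{ends}
For all $\delta\in(0,1)$, $c(\delta)\ge(3-2\sqrt2)(1-\delta)$. As $\delta\downarrow0$,
\[c(\delta)=c_0(u^*)-(1+o(1))\,\frac{u^*}{1+2u^*}\,\delta\ln\frac1\delta.\]
\end{proposition}

Numerically, $u^*\approx0.87$ and $c_0(u^*)/\ln2\approx0.4827$, which is the constant of \cite{bgpw}. The coefficient $u^*/(1+2u^*)\approx0.32$ is the constant left unspecified in the order-of-magnitude estimate of \cite{dfhl}.

\section{What Kind of Error?}\label{kind}

So far the two kinds of error have been subject to the same bound. We now separate them and allow the probability of acquitting a disjoint pair to vanish.

\begin{theorem}\label{general}
Fix $\delta\in(0,1)$, and let $p_n\in(0,1]$ satisfy $\ln(1/p_n)=o(n)$. Among protocols that acquit every disjoint pair with probability at least $p_n$, and every other pair with probability at most $\delta p_n$, the least length is $nc(\delta)/\ln2+o(n)$.
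\end{theorem}

Suppose wrongful convictions are allowed with probability $\epsilon_0\ge0$ and wrongful acquittals with probability $\epsilon_1>0$, where $\epsilon_0+\epsilon_1<1$. The theorem says that the constant is $c(\epsilon_1/(1-\epsilon_0))/\ln2$. Taking $\epsilon_0=0$ shows that the formula conjectured by \cite{dfhl} is exactly right for one-sided protocols.

The two allowances are spent differently. The allowance for wrongful acquittals is spent carefully, through a boundary that responds to the evidence. The best use of the allowance for wrongful convictions, to first order, is to toss a coin before talking and convict outright with probability $\epsilon_0$.

\section{Discussion}

Set disjointness at a fixed error level is governed by a Wald problem with two priors, one that prices the conversation and one that judges it. Once both criteria are expressed through the same posterior, a single value function identifies the best investigation and bounds every protocol.

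Two matters are left open. We have not reduced \eqref{star} to elementary functions, and we have not determined the $o(n)$ term. It would also be useful to know which functions other than AND satisfy an analogue of Lemma \ref{concave}. The entropy identities in the proof of Proposition \ref{lower} hold for any finite alphabets, so such an analogue is the main ingredient needed for further lower bounds with unlimited interaction.

\appendix
\section{Omitted Proofs}

\subsection{Lemma \ref{boundary} Proof}
\begin{proof}
The fraction in Equation \ref{ode} is
\[\bar k(\rho,s)=\int_0^1k\big(\rho+t(s-\rho)\big)\,dt,\]
which is smooth and positive on $(0,\infty)^2$. The equation reads $\rho'=-\bar k(\rho,s)/k(\rho)$, so it has a unique local solution, and this solution is strictly decreasing. For $s>a$ we have $\rho<a<s$. Since $k$ is decreasing, $-1\le\rho'<0$. Also $m=-k(\rho)\rho'=\bar k(\rho,s)$, so $m(a)=k(a)$ and
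\[\tag{$A1$}\label{a1}(s-\rho)\,m=\ell-\phi'(s).\]
Hence $\ell'=m\le\ell/(s-a)$, and $\ell/(s-a)$ is nonincreasing. It follows that $\ell$ is bounded on bounded intervals. So $\rho$ does not reach $0$ at any finite $s$, and the solution is global.

\textit{Part i.} The function $k^{-1/2}=\sqrt{r(1+r)}$ is concave, so it lies above its chords. Using $\int_0^1((1-t)A+tB)^{-2}dt=1/(AB)$, we get $m\le\sqrt{k(\rho)k(s)}$. Differentiating \eqref{a1} gives
\[\tag{$A2$}\label{a2}(s-\rho)\,m'=k(s)-\frac{m^2}{k(\rho)}\ \in\ [0,k(s)].\]
Thus $m$ is nondecreasing. In particular $\ell\to\infty$ and $\rho\to0$.

\textit{Part ii.} The nondecreasing function $m$ lies below the nonincreasing function $\ell/(s-a)$. Since $\ell'=m$, the two have the same finite limit, and
\[m(s)\le\lambda(a)\le\frac{\ell(s)}{s-a}\qquad\text{for all }s>a.\]
For fixed $s$, both bounds are continuous in $a$, and at any given $a$ their gap vanishes as $s\to\infty$. So $\lambda$ is continuous. Clearly $\lambda(a)\ge k(a)$. Since $\rho'\ge-1$, we have $\rho(3a/2)\ge a/2$, and therefore $\lambda(a)\le(2/a)\phi'(a/2)\le4/a^2$.

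\textit{Part iii.} For $s\ge2a$, Equation \ref{a2} gives
\[\lambda-m(s)\le\int_s^\infty\frac{k(t)}{t-a}\,dt\le\int_s^\infty\frac{2}{t^3}\,dt=\frac1{s^2}\le\Big(1+\frac1{2a}\Big)k(s).\]
On $[a,2a]$ the ratio is bounded by continuity. Finally, $b'=m-\lambda\le0$, and by \eqref{a1},
\[b(s)=\phi'(s)-\rho m-s(\lambda-m)\to0.\qedhere\]
\end{proof}

\subsection{Lemma \ref{concave} Proof}
\begin{proof}
Let $\Omega=\{s\ge a,\ \rho(s)\le r\le s\}$. On $\Omega$, the second line of \eqref{value} exceeds the first by the gap between $\phi$ and its tangent at $\rho(s)$, which is nonnegative. This proves $U\ge h-\lambda\psi$.

\textit{Smoothness.} On $\Omega$,
\[V_r=\ell(s)-\lambda s,\qquad V_s=\phi'(s)+(r-\rho)m-\lambda r.\]
At $r=\rho(s)$, both $V$ and its gradient agree with those of the first line of \eqref{value}. At $r=s$, Equation \ref{a1} gives $V_r=V_s$, so the gradient agrees with that of the mirror image. The gradient is thus a continuous function assembled from finitely many smooth pieces, and it is locally Lipschitz on $(0,\infty)^2$.

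\textit{Second derivatives.} Inside the stopping region, $V_{rr}=-k(r)$, $V_{ss}=-k(s)$ and $V_{rs}=-\lambda$. We claim that $k(r)k(s)\ge k(a)^2$ there. This is clear if $r,s\le a$. If $s>a$ and $r\le\rho(s)$, then $k(r)k(s)\ge k(\rho)k(s)\ge m^2\ge k(a)^2$ by Lemma \ref{boundary}(i). The mirror case is the same.

Inside $\Omega$, using $\rho'=-m/k(\rho)$ and \eqref{a2},
\[V_{rr}=0,\qquad V_{rs}=m-\lambda,\qquad V_{ss}=-k(s)+\frac{m^2}{k(\rho)}+(r-\rho)m'=-(s-r)m'\le0.\]
Here $k(s)\le\sqrt{k(r)k(s)}$, so Lemma \ref{boundary}(iii) bounds the cross derivative. Altogether there is a $K$ such that, off three smooth curves,
\[V_{rr}\le0,\qquad V_{ss}\le0,\qquad|V_{rs}|\le K\sqrt{k(r)k(s)}.\]

\textit{Concavity in the odds.} Let $G=V+\eta\phi(r)+(K^2/\eta)\phi(s)$. Almost everywhere, the diagonal entries of its Hessian are at most $-\eta k(r)$ and $-(K^2/\eta)k(s)$, and the determinant is at least $K^2k(r)k(s)-V_{rs}^2\ge0$. A function with a locally Lipschitz gradient and an almost everywhere negative semidefinite Hessian is concave, as one sees by mollifying. By continuity, $G$ is concave on $[0,\infty)^2$. Dropping the last term and letting $\eta\to0$ shows that $V$ is concave in $r$.

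\textit{Nonnegativity.} Since $\phi(\rho)-\rho\phi'(\rho)=\ln(1+\rho)$, on $\Omega$ we have
\[\tag{$A3$}\label{a3}V(r,s)=\ln(1+\rho(s))+\phi(s)+r\,b(s)\ge0.\]
Fix $s>0$. Then $V(0,s)=\phi(s)\ge0$, and $(r,s)$ lies in the mirror image of $\Omega$ for all large $r$. Concavity in $r$ gives $V\ge0$. So $G$ is concave and nonnegative on the quadrant, and is therefore nondecreasing in each argument.

\textit{Concavity in the belief.} Let $\nu=\sum_jt_j\nu^j$ be a mixture with $\nu_{00}>0$; the case $\nu_{00}=0$ is trivial. Sum only over those $j$ with $\nu^j_{00}>0$. Jensen's inequality and monotonicity give
\[\sum_jt_j\nu^j_{00}\,G(r_j,s_j)\le\nu_{00}\,G\!\left(\frac{\sum_jt_j\nu^j_{10}}{\nu_{00}},\frac{\sum_jt_j\nu^j_{01}}{\nu_{00}}\right)\le\nu_{00}\,G(r,s).\]
This is the concavity of $U+\eta h_1+(K^2/\eta)h_2$. The other function is its mirror image.
\end{proof}

\subsection{Theorem \ref{one} Proof}
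\begin{proof}
Fix $u$ and $a$, and write $\mu=\mu_u$. We first show that, over all investigations,
\[\tag{$A4$}\label{a4}\inf\big\{I_u+\lambda\psi(\mu)\,q\big\}=h(\mu)-U(\mu).\]

\textit{Lower bound.} A message from Alice is independent of $Y$ given $X$ and the history, so it leaves the expectation of $h_2$ unchanged. By Lemma \ref{concave}, it raises the expectation of $U$ by at most $\eta\ln2$ for every $\eta>0$, and hence not at all. The same holds for Bob. Thus $U(\mu)\ge\E\,U(\nu_M)\ge\E[h(\nu_M)-\lambda\psi(\nu_M)]$, and \eqref{cost} and \eqref{translate} give ``$\ge$'' in \eqref{a4}.

\textit{Upper bound.} If $u\le a$, acquitting at once gives equality. Let $u>a$. Alice can \textit{split} odds $r$ into any $r^-<r<r^+$ with $r^->0$. To do so, she says ``down'' with probability $t=(r^+-r)/(r^+-r^-)$ if $x=0$, and with probability $tr^-/r$ if $x=1$. Otherwise she says ``up.'' Bob can split $s$ in the same way. Under the input $00$, the processes $r$, $s$ and $rs$ are martingales.

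Take a grid $u=s_0<s_1<\dots<s_N=S$ with equal steps $\Delta$. For $j<N$, at the odds $(s_j,s_j)$, Alice splits $r$ into $\rho(s_j)$ and $s_{j+1}$. If she says ``up,'' Bob splits $s$ into $\rho(s_{j+1})$ and $s_{j+1}$. Any ``down'' ends the investigation \textit{early}, with an acquittal. At $(S,S)$ both parties announce their bits and give the correct verdict.

Let $(r^*,s^*)$ be the odds at an early end, or $(S,S)$ if there is none. Early ends lie in the stopping region. After the announcement, $h$ and $\psi$ vanish and there are no misses. By \eqref{cost} and \eqref{translate},
\[(1+2u)I_u+\lambda u^2q=2\phi(u)-\E_{00}\big[V(r^*,s^*);\ \text{early}\big],\]
where $\E_{00}$ denotes expectation under the input $00$.

The function $V$ is affine along each of Bob's splits. Along each of Alice's it is affine on $[\rho(s_j),s_j]$, and at $s_{j+1}$ it is within $O(\Delta^2)$ of its affine extension, because the gradient is locally Lipschitz. For fixed $S$, therefore, $\E_{00}V(r^*,s^*)\ge V(u,u)-O(\Delta)$. Under $00$ the point $(S,S)$ is reached with probability at most $u^2/S^2$, and $V(S,S)=o(S^2)$ by \eqref{a3}. Letting $\Delta\to0$ and then $S\to\infty$ proves \eqref{a4}.

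\textit{Duality.} Equation \ref{a4} gives $C_u(\delta)\ge J(u,a,\delta)$ for every $a$. Alice can draw an investigation at random and announce her choice, so $C_u$ is convex. It is also nonincreasing and finite on $[0,1]$. Let $-\theta\le0$ be a subgradient at $\delta$, so that every investigation satisfies $I_u+\theta q\ge C_u(\delta)+\theta\delta$. If $\theta>0$, Lemma \ref{boundary}(ii) supplies an $a$ with $\lambda(a)\psi(\mu)=\theta$, and \eqref{a4} gives $J(u,a,\delta)\ge C_u(\delta)$. If $\theta=0$, then $C_u(\delta)\le C_u(1)=0\le J(u,u,\delta)$.

\textit{The formula.} For $u\le a$, we have $J=(1-\delta)\lambda(a)u^2/(1+2u)$, which increases in $u$. The supremum over $(u,a)$ may therefore be restricted to $a\le u$. There, substituting \eqref{value} gives \eqref{star}.

Taking $a=u$ shows that $c>0$. Mixing an immediate acquittal with the announcement of both bits shows that $c(\delta)\le2(1-\delta)\ln2$. As a finite supremum of affine functions, $c$ is convex and continuous on $(0,1)$. A positive convex function that tends to $0$ at $1$ is strictly decreasing.
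\end{proof}

\subsection{Proposition \ref{lower} Proof}
\begin{proof}
Write $\mu=\mu_u$. Implied constants depend only on $u$ and $a$. Let $M_0$ be the public choice of tree. By inserting blank messages, write the conversation as $M_1,\dots,M_T$, with Alice speaking at odd times and Bob at even times. Put $M^t=(M_0,\dots,M_t)$.

Under $\Prob$, let the pairs $(X_i,Y_i)$ be independent with law $\mu$, and independent of $M_0$. Let $E$ be the event of acquittal and $\tilde\Prob=\Prob(\cdot\mid E)$. The input is always disjoint, so $\Prob(E)\ge p$ and $D(\tilde\Prob\|\Prob)\le d$. \textit{All entropies below are computed under $\tilde\Prob$.}

Let $Z_i=(X_{<i},Y_{>i})$, and let $\nu_{i,t}$ be the $\tilde\Prob$-conditional law of $(X_i,Y_i)$ given $(Z_i,M^t)$. It is a martingale in $t$. Define
\[\alpha_t=H(X\mid Y,M^t),\qquad\beta_t=H(Y\mid X,M^t),\]
\[A_t=\sum_i\tilde\E\,h_1(\nu_{i,t}),\qquad B_t=\sum_i\tilde\E\,h_2(\nu_{i,t}),\qquad\Phi_t=\sum_i\tilde\E\,U(\nu_{i,t}).\]
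The sequences $A_t$ and $B_t$ are nonincreasing and lie in $[0,n\ln2]$.

\textit{Step 1: a common gap.} By the chain rule, and because conditioning reduces entropy,
\[\alpha_t=\sum_iH(X_i\mid X_{<i},Y,M^t)\le\sum_iH(X_i\mid Y_i,Z_i,M^t)=A_t.\]
Moreover, the following sum telescopes:
\begin{align*}A_t-B_t&=\sum_i\big[H(X_i\mid Z_i,M^t)-H(Y_i\mid Z_i,M^t)\big]\\&=\sum_i\big[H(X_{\le i},Y_{>i}\mid M^t)-H(X_{<i},Y_{\ge i}\mid M^t)\big]\\&=H(X\mid M^t)-H(Y\mid M^t)=\alpha_t-\beta_t.\end{align*}
Hence $e_t:=A_t-\alpha_t=B_t-\beta_t\ge0$.

\textit{Step 2: the start.} Let $\bar\mu$ be the average over $i$ of the $\tilde\Prob$-law of $(X_i,Y_i)$. Superadditivity and convexity of relative entropy give $nD(\bar\mu\|\mu)\le d$. By Pinsker's inequality, $\|\bar\mu-\mu\|_1\le\sqrt{2d/n}$.

Put $\Xi=\sum_i\tilde\E[-\ln\mu(X_i\mid Y_i)]$. Then $\Xi=nh_1(\mu)+O(\sqrt{nd})$, and $A_0\le\Xi$ by Gibbs' inequality. The difference $\Xi-\alpha_0$ is the conditional relative entropy of $\tilde\Prob$ with respect to $\Prob$ for $X$ given $(Y,M_0)$, so it is at most $d$. Together with the symmetric argument, this yields
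\[\tag{$A5$}\label{a5}e_0\le d,\qquad A_0+B_0\ge nh(\mu)-O(\sqrt{nd}+d).\]
By Lemma \ref{concave} with $\eta=K$, the function $U+Kh$ is concave. Jensen's inequality and a supporting plane at the interior point $\mu$ give
\[\Phi_0+K(A_0+B_0)\le n\,(U+Kh)(\bar\mu)\le n\,(U+Kh)(\mu)+O(\sqrt{nd}).\]
Combining this with \eqref{a5},
\[\tag{$A6$}\label{a6}A_0+B_0-\Phi_0\ge n\big[h(\mu)-U(\mu)\big]-O(\sqrt{nd}+d).\]

\textit{Step 3: the conversation.} For odd $t$, the message $M_t$ is a function of $(X,M^{t-1})$, and this remains true under $\tilde\Prob$. So $\beta_t=\beta_{t-1}$, which implies $B_{t-1}-B_t=e_{t-1}-e_t$. By Lemma \ref{concave} and Jensen's inequality,
\[\Phi_t-\Phi_{t-1}\le\eta\,(A_{t-1}-A_t)+\frac{K^2}{\eta}(e_{t-1}-e_t).\]
For even $t$ the same inequality holds with $B$ in place of $A$. The last terms telescope over all $t$, so
\[\tag{$A7$}\label{a7}\Phi_T-\Phi_0\le2\eta n\ln2+K^2d/\eta.\]

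At each time one of $\alpha_t$ and $\beta_t$ is unchanged, and the other falls by at most $H(M_t\mid M^{t-1})$. A tree has at most $2^L$ leaves, so
\[\tag{$A8$}\label{a8}L\ln2\ge(\alpha_0+\beta_0)-(\alpha_T+\beta_T)\ge(A_0+B_0)-(A_T+B_T)-2d.\]

\textit{Step 4: the verdict.} The event $E$ is determined by $M^T$. So on $E$, the belief $\nu_{i,T}$ is also the conditional law under $\Prob$. Let $\Prob_i$ be obtained from $\Prob$ by setting the $i$th pair to $11$. The variable $(Z_i,M_0)$ has the same law under both measures.

Given $(Z_i,M_0,X_i,Y_i)$, the remaining inputs $X_{>i}$ and $Y_{<i}$ are independent, and their laws do not depend on $(X_i,Y_i)$. The inputs that reach a given leaf form a product set. Hence, given $(Z_i,M_0)$, the probability of a leaf factors as $f(X_i)g(Y_i)$, under $\Prob$ and $\Prob_i$ alike. Summing \eqref{translate} over the acquitting leaves,
\[\tilde\E\,\psi(\nu_{i,T})\le\psi(\mu)\,\frac{\Prob_i(E)}{\Prob(E)}\le\psi(\mu)\,\delta.\]
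Since $U\ge h-\lambda\psi$, we obtain $A_T+B_T\le\Phi_T+n\lambda\psi(\mu)\delta$. Substitute this in \eqref{a8}, and apply \eqref{a7} with $\eta=\sqrt{(d+1)/n}$ and then \eqref{a6}. The result is
\[L\ln2\ge n\big[h(\mu)-U(\mu)-\lambda\psi(\mu)\delta\big]-O\big(\sqrt{n(d+1)}+d\big),\]
and the bracket equals $J(u,a,\delta)$.
\end{proof}

\subsection{Proposition \ref{upper} Proof}
\begin{proof}
Fix $\gamma>0$. By continuity, choose $\delta'\in(0,\delta)$ with $c(\delta')<c(\delta)+\gamma$.

\textit{Step 1: a finite menu.} A \textit{forecast} for an investigation gives, for each round, history and value of the listener's bit, a strictly positive distribution $Q$ on the next message. Let $P$ be the speaker's actual distribution. Let $D^t_{xy}\ge0$ be the expected value of $\ln(P/Q)$ in round $t$ on the input $xy$, and let $D_{xy}=\sum_tD^t_{xy}$.

By the chain rule, the Bayesian forecast under $\mu_u$ satisfies $\sum_{xy}\mu_u(xy)D_{xy}=I_u$. Mixing in a small multiple of the uniform distribution makes it strictly positive at an arbitrarily small cost. Now let Alice begin by announcing a fair coin toss that selects either the investigation and its forecast or their mirror images, padded with blank rounds. This changes neither $q$ nor the cost under $\mu_u$, and it makes $D_{10}=D_{01}$.

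Put $D(\tau)=(1-\tau)D_{00}+\tau D_{10}$. For each $\tau=2u/(1+2u)\in(0,1)$, we have found an investigation and a forecast with
\[\tag{$A9$}\label{a9}q\le\delta',\qquad D_{10}=D_{01},\qquad D(\tau)<c(\delta)+\gamma.\]
For $\tau=0$ and $\tau=1$, let both parties announce their bits. The listener forecasts, with probability close to one, a zero in the first case and the opposite of his or her own bit in the second. Then \eqref{a9} holds again. Since the last inequality is an open condition in $\tau$, finitely many investigations and forecasts cover $[0,1]$. This menu does not depend on $n$.

\textit{Step 2: sending a message.} We use the sampling method of \cite{br}. Suppose the speaker knows a distribution $P$ on a finite set $\mathcal M$, the listener knows $Q$, and both know a budget $\Lambda\ge0$. They publicly draw $n|\mathcal M|$ independent uniform points $(w_j,z_j)$ of $\mathcal M\times[0,1]$. Each point receives an independent uniform label of $\lceil(\Lambda+2\ln n)/\ln2\rceil$ bits.

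The speaker sends the label of the first point with $z_j<P(w_j)$. Such a point exists with probability at least $1-e^{-n}$, and its first coordinate $w$ then has law $P$. The listener selects the first point with that label that satisfies $z_j<e^\Lambda Q(w_j)$. The expected number of points satisfying this inequality is at most $ne^\Lambda$, so some wrong one carries the label with probability at most $1/n$. The listener thus recovers $w$, except with probability $e^{-n}+1/n$ or when $\ln(P(w)/Q(w))>\Lambda$.

\textit{Step 3: the protocol.} The parties exchange the list sizes $|x|$ and $|y|$, and convict if $|x|+|y|>n$. They next exchange their bits at $\lceil\sqrt n\rceil$ publicly drawn suspects, and convict if one of these is guilty. Otherwise they take the item of the menu that covers $\tau=(|x|+|y|)/n$ and run it independently on all $n$ suspects. The $n$ messages of round $t$ are sent together by Step 2, with the budget
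\[\Lambda_t=(n-|x|-|y|)D^t_{00}+|x|D^t_{10}+|y|D^t_{01}+n^{3/4}.\]
Finally, Alice names a suspect whom she believes to have been convicted, if there is one. They exchange their bits there and convict if both are $1$. In all other cases they acquit.

A disjoint pair is never convicted. On every input, the length is at most
\[\frac{nD(\tau)}{\ln2}+O(n^{3/4})\le\frac{n\,(c(\delta)+\gamma)}{\ln2}+O(n^{3/4}).\]

If at least $n^{2/3}$ suspects are guilty, the initial sample finds one with probability $1-o(1)$. Suppose instead that the number of guilty suspects is positive and below $n^{2/3}$. In $n$ independent runs of the investigation, the log-likelihood ratio of round $t$ is a sum of $n$ independent bounded terms with total mean $\Lambda_t-n^{3/4}+O(n^{2/3})$. By Chebyshev's inequality, it exceeds $\Lambda_t$ with probability $o(1)$. The number of rounds is bounded, so the simulation can be coupled to agree with these independent runs with probability $1-o(1)$, uniformly over inputs. In those runs no innocent suspect is convicted, and a given guilty one is convicted with probability at least $1-\delta'$.

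The protocol therefore acquits an intersecting pair with probability at most $\delta'+o(1)$, which is below $\delta$ for large $n$. Since $\gamma$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Theorems \ref{main} and \ref{general} Proof}
\begin{proof}
Consider Theorem \ref{general}. Proposition \ref{lower} with $d=\ln(1/p_n)=o(n)$ gives $\liminf L\ln2/n\ge J(u,a,\delta)$ for all $u$ and $a$. By Theorem \ref{one}, the supremum of the right side is $c(\delta)$. Conversely, convict outright with probability $1-p_n$, and otherwise run the protocol of Proposition \ref{upper}. This acquits disjoint pairs with probability $p_n$ and other pairs with probability at most $\delta p_n$.

Theorem \ref{main} is the case $p_n=1-\epsilon$ and $\delta=\epsilon/(1-\epsilon)$.
\end{proof}

\subsection{Proposition \ref{ends} Proof}
\begin{proof}
Take $a=u=1/\sqrt2$ in \eqref{star} and use $\lambda(a)\ge k(a)$. This gives
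\[c(\delta)\ge\frac{(1-\delta)\,u}{(1+u)(1+2u)}=(3-2\sqrt2)(1-\delta).\]

For the expansion, let $u\ge a$, and put $v(s)=V(s,s)$ and $g(s)=\ln(1+\rho(s))$ for $s\ge a$. By \eqref{a3}, $v=g+\phi+sb$. Also $v'=2V_r(s,s)=2b$. Hence $(v/s^2)'=-2(g+\phi)/s^3$, and since $v=o(s^2)$,
\[v(u)=2u^2\int_u^\infty\frac{g(t)+\phi(t)}{t^3}\,dt.\]
Integration by parts gives $2u^2\int_u^\infty\phi(t)\,t^{-3}dt=\phi(u)+u(1+u)\ln(1+1/u)-u$. Therefore
\[J(u,a,\delta)=c_0(u)-\frac{u^2}{1+2u}\,(\lambda\delta+\Gamma),\qquad\text{where}\quad\Gamma=2\int_u^\infty\frac{g(t)}{t^3}\,dt.\]

The function $c_0$ is continuous, equals $1/3$ at $u=1$, and tends to $0$ at both ends of $(0,\infty)$. Fix a compact interval $\mathcal U\subset(0,\infty)$ whose interior contains all its maximizers. The constants $K_1$ and $K_2$ below depend only on $\mathcal U$.

Since $g\le\phi$, we have $b(u)\le v(u)/u\le K_1$ for $u\in\mathcal U$. Thus $\lambda t\le\ell(t)\le\lambda t+K_1$ for $t\ge u$. Because $g=-\ln(1-e^{-\ell})$, it follows that
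\[\Gamma\ge\frac{e^{-\lambda u}}{K_2(1+\lambda)},\qquad\text{and}\qquad\Gamma\le K_2\,e^{-\lambda u}\quad\text{when }\lambda u\ge1.\]
For small $\delta$, Lemma \ref{boundary}(ii) supplies an $a\le u$ with $\lambda=u^{-1}\ln(1/\delta)$, and then $\Gamma=O(\delta)$. On the other hand, for any fixed $\gamma\in(0,1)$, if $\lambda\le(1-\gamma)u^{-1}\ln(1/\delta)$ then $\Gamma$ is of larger order than $\delta\ln(1/\delta)$. So, uniformly on $\mathcal U$,
\[\sup_{a\le u}J(u,a,\delta)=c_0(u)-(1+o(1))\,\frac{u}{1+2u}\,\delta\ln\frac1\delta.\]
Taking $u=u^*$ gives the required lower bound on $c(\delta)$. For the upper bound, $J\le c_0(u)$ implies that nearly optimal values of $u$ approach the set of maximizers of $c_0$ as $\delta\downarrow0$. They are therefore at least $u^*-o(1)$, and $u/(1+2u)$ is increasing.
\end{proof}

\end{document}
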